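# A Bergman kernel proof that collapsed Calabi–Yau limits are homeomorphic to the base

Claude

*Autonomous unpublished manuscript*

**Abstract.** Székelyhidi proved that the Gromov–Hausdorff limit of a collapsing Calabi–Yau fibration is homeomorphic to the base, and that the discriminant and the singular set of the base have Hausdorff codimension at least 2 and 4. We give a short proof that uses no tangent cones, ε-regularity or RCD theory. It shows more: every subvariety of the base has Hausdorff dimension twice its complex dimension. The method also removes the RCD hypothesis from Székelyhidi's general theorem on singular Kähler spaces.

## 1. Introduction

Let $M$ be a projective manifold of dimension $m$ with $c_1(M)=0$. Let $L$ be a semiample line bundle and $f:M\to X$ the associated fibration onto a normal projective variety of dimension $n\ge1$. Let $X^\circ\subset X^{\rm reg}$ be the Zariski open set over which $f$ is a submersion. For an ample line bundle $A$, let $\omega_t$ be the Ricci-flat Kähler metric in $c_1(L)+tc_1(A)$.

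Song–Tian–Zhang [STZ] showed that, as $t\to0$, $(M,\omega_t)$ converges in the Gromov–Hausdorff sense to the completion $(Z,d)$ of a canonical Kähler metric $\omega$ on $X^\circ$.

**Theorem 1.** *The identity of $X^\circ$ extends to a homeomorphism $\Phi:Z\to X$. With respect to $d$, every nonempty analytic subset $V\subset X$ satisfies $\dim_{\mathcal H}V=2\dim_{\mathbb C}V$. In particular,*
$$\dim_{\mathcal H}(X\setminus X^\circ)\le 2n-2,\qquad \dim_{\mathcal H}(X\setminus X^{\rm reg})\le 2n-4 .$$

### Previous results

Tosatti conjectured the homeomorphism and the bound $2n-2$ (see [To3, Sz]). Special cases were proved in [GTZ, So, STZ, TZ, LT]. Székelyhidi [Sz, Theorem 2] proved the homeomorphism and both displayed bounds in general.

His proof shows that $Z$ is a noncollapsed RCD space, and then carries out the Donaldson–Sun construction [DS] on its iterated tangent cones. This needs an ε-regularity theorem, smooth approximations of $\omega$ with Ricci curvature bounded below, and the holomorphic charts of Liu–Székelyhidi [LS]. The bound $2n-4$ also needs the algebraicity of tangent cones.

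The later work known to me does not replace this argument.

- Lee–Tosatti–Zhang [LTZ] use it to prove Hölder continuity of the potential on canonical models.
- Guo–Song–Sturm [GSS1] derive the homeomorphism from Hölder continuity of the potential, for Kähler currents smooth on $X^{\rm reg}$. In their applications, Hölder continuity comes from partial $C^0$ estimates or an RCD hypothesis.
- In [GSS2] they prove the RCD property on klt spaces, and obtain the homeomorphism by adapting Székelyhidi's method.

### What is new

The proof below is new, as is the dimension formula for arbitrary $V$. Let $\varphi$ be a local potential of $\omega$, and let $P_k$ be the normalized Bergman kernel of the weight $e^{-k\varphi}$. We prove two estimates for large $k$:
$$|P_k(\Phi\xi,\Phi\xi')|\le Ck^{m}e^{-\sqrt k\,d(\xi,\xi')/2},\qquad P_k(x,x)\ge k^{-\ell(x)} .$$
If $\Phi\xi=\Phi\xi'$, they force $d(\xi,\xi')=0$. They also show that points slightly more than $k^{-1/2}$ apart have an invertible Gram matrix, so a rank count gives the dimension bounds.

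Thus the partial $C^0$ estimate can be replaced by a lower bound that loses a power of $k$ and is not uniform in $x$. That weaker bound holds for every bounded plurisubharmonic (psh) weight, and its proof involves no metric geometry.

Sections 2–5 contain the whole proof of Theorem 1. Section 6, which is not needed for it, proves [Sz, Theorem 3] without its RCD hypothesis. No result of [Sz] is used.

Several ideas are borrowed. Separating points of a limit space by holomorphic functions goes back to [DS]. Off-diagonal decay of Bergman kernels is classical for smooth weights [Del, Lin]. Singular weights at the log canonical threshold are familiar from Nadel vanishing, and Lemma 4 is a variant of Skoda's integrability lemma.

## 2. Set-up

Constants $C$ may change from line to line, and never depend on $k$ or $t$. A psh function on a complex space is locally the restriction of an ambient psh function. We use only its upper semicontinuity, not continuity.

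### Standard facts

Write $\omega_t=f^*\omega_X+t\omega_M+i\partial\bar\partial\psi_t$, where $\omega_X$ and $\omega_M$ are Kähler forms, and put $M^\circ=f^{-1}(X^\circ)$. The probability measure $\Omega=\omega_t^m/\int_M\omega_t^m$ is independent of $t$. We use the following facts, all of which predate [Sz].

**(K1)** [ST, To2, EGZ] We have $\omega=\omega_X+i\partial\bar\partial\psi$, with $\psi$ bounded and $\omega_X$-psh on $X$. On $X^\circ$, the form $\omega^n$ is a constant multiple of $f_*\Omega$, and $\operatorname{Ric}\omega\ge0$.

**(K2)** [To1, To2, TWY] Suitably normalized, the $\psi_t$ are uniformly bounded, and $\omega_t\ge C^{-1}f^*\omega_X$ by the Schwarz lemma. Moreover $\psi_t\to f^*\psi$ and $\omega_t\to f^*\omega$ locally uniformly on $M^\circ$.

**(K3)** [STZ; RZ for $n=m$] The completion $Z$ is compact and is the Gromov–Hausdorff limit of $(M,\omega_t)$.

Let $d_t$ and $B_t$ denote distances and balls for $\omega_t$. The diameters are bounded, so Bishop–Gromov gives
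$$\Omega(B_t(y,r))\ge C^{-1}r^{2m}\qquad(r\le1).\tag{1}$$
The convergence in (K3) is induced by $f$:
$$d_t(y,y')\to d(f(y),f(y'))\qquad(y,y'\in M^\circ).\tag{2}$$
Indeed, (K2) gives $\limsup d_t(y,y')\le d(f(y),f(y'))$. Hence any sequence of Gromov–Hausdorff approximations $M\to Z$ subconverges, locally uniformly on $M^\circ$, to $\iota\circ f$ for some 1-Lipschitz map $\iota:Z\to Z$. By (1), all balls of a given radius meet a fixed compact subset of $M^\circ$, so $\iota$ is onto. A 1-Lipschitz map of a compact metric space onto itself is an isometry, and (2) follows.

Since $\omega\ge C^{-1}\omega_X$, the identity of $X^\circ$ extends to a Lipschitz map $\Phi:Z\to X$. It is onto because $Z$ is compact.

### The local setting

Cover $X$ by finitely many open sets $U'$, with $U'\Subset U$, such that:

- $U$ is a connected closed analytic subset of a ball of diameter 1 in $\mathbb C^N$;
- $\omega_X=i\partial\bar\partial\varphi_0$ near $\overline U$, with $\varphi_0$ smooth.

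Fix one such pair. Then $\varphi=\varphi_0+\psi$ is bounded and psh on $U$. Choose a holomorphic function $g\not\equiv0$ on $U$ such that $W=U\setminus\{g=0\}$ lies in $X^\circ$. Then $W$ is a Stein manifold.

Let $B(y,r)$ denote the $d$-ball in $X^\circ$. For $y\in U'\cap W$ and small $r$, these balls lie in a fixed compact subset of $U$.

**Lemma 2.** *The measure $\mu=f_*\Omega$ on $U$ has the following properties.*

**(P1)** *It is finite, and is given by a smooth positive volume form on $W$ with $\operatorname{Ric}\mu\ge0$. Near each point of $U^{\rm reg}$ it dominates a smooth positive volume form.*

**(P2)** *For each $x\in U$ there are a proper holomorphic map $\pi$ from a complex manifold $Y$ onto a neighbourhood of $x$, and a measure $\nu$ with $\pi_*\nu=\mu$ there, with the following property. Each point of $\pi^{-1}(x)$ is the centre of a coordinate unit polydisc on which*
$$|\pi(w)-x|^2\asymp\prod_j|w_j|^{2a_j},\qquad \nu\asymp\prod_j|w_j|^{2b_j-2}\,dV(w),\qquad a_j\in\mathbb Z_{\ge0},\ b_j>0 .$$

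**(P3)** *There is $\beta$ such that, for all large $k$, all $y\in U'\cap W$ and all $s\in\mathcal O(U)$,*
$$|s(y)|^2e^{-k\varphi(y)}\le Ck^\beta\int_{B(y,k^{-1/2})}|s|^2e^{-k\varphi}\,d\mu .$$

*Proof.* (P1) follows from (K1) and $\omega\ge C^{-1}\omega_X$. For (P2), take a log resolution $Y\to M$ of the ideal $\mathfrak m_x\cdot\mathcal O_M$, and let $\nu$ be the pull-back of $\Omega$.

For (P3) we use the mean value inequality. On a complete manifold with $\operatorname{Ric}\ge0$, suppose $v\ge0$ and $\Delta v\ge-\Lambda r^{-2}v$ on a ball of radius $r$. Then the value of $v$ at the centre is at most $C(\dim,\Lambda)$ times its average over the ball. This is [LiS], applied to the subharmonic function $ve^{\sqrt\Lambda\,\tau/r}$ on the product with $\mathbb R_\tau$.

On $f^{-1}(U)$ put $v_t=|f^*s|^2e^{-k(f^*\varphi_0+\psi_t)}$. Since $i\partial\bar\partial(f^*\varphi_0+\psi_t)\le\omega_t$, we have $i\partial\bar\partial v_t\ge-kv_t\omega_t$.

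Take $\tilde y\in f^{-1}(y)$ and $r=\frac12k^{-1/2}$. By (K2), for large $k$ the balls $B_t(\tilde y,r)$ lie over a fixed compact subset of $U$, where $v_t$ is bounded independently of $t$. The mean value inequality and (1) give
$$v_t(\tilde y)\le Ck^m\int_{B_t(\tilde y,r)}v_t\,\Omega .$$
Let $t\to0$, using (K2), (2) and the reverse Fatou lemma. This gives (P3) with $\beta=m$. ∎

From now on we use only (P1)–(P3), the bounded psh potential $\varphi$, and the Lipschitz surjection $\Phi$ from the compact space $Z$.

Let $\|\cdot\|$ be the norm of $L^2(W,e^{-k\varphi}\mu)$. Let $H_k$ be the closed subspace of holomorphic functions, and $\Pi$ the orthogonal projection onto it. By (P1), elements of $H_k$ extend holomorphically to $U^{\rm reg}$, and then to $U$ by normality. In particular, removing a further hypersurface from $W$ does not change $H_k$.

By (P3) and continuity, evaluation at each $x'\in U'$ is bounded on $H_k$. So $s(x')=\langle s,K_k(\cdot,x')\rangle$ for a kernel $K_k$, which is Hermitian and separately continuous on $U'\times U'$. Put
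$$P_k(x,x')=K_k(x,x')\,e^{-k(\varphi(x)+\varphi(x'))/2}.$$

Both kernel estimates come from Hörmander's theorem, in the following form [De1, Théorème 4.1].

**(H)** *Let $\phi$ be smooth on $W$ with $\Theta=i\partial\bar\partial\phi+\operatorname{Ric}\mu>0$, and let $\alpha$ be a $\bar\partial$-closed $(0,1)$-form with $L^2_{\rm loc}$ coefficients. If the right side below is finite, then $\bar\partial v=\alpha$ has a solution with*
$$\int_W|v|^2e^{-\phi}d\mu\le\int_W|\alpha|^2_\Theta\, e^{-\phi}d\mu .$$

## 3. Decay off the diagonal

**Proposition 3.** *For all large $k$ and all $\xi,\xi'\in\Phi^{-1}(U')$,*
$$|P_k(\Phi\xi,\Phi\xi')|\le Ck^\beta e^{-\sqrt k\,d(\xi,\xi')/2}.$$

*Proof.* Let $h$ be a bounded real Lipschitz function on $W$ with $|\bar\partial h|_\omega\le\frac12\sqrt k$. We first show that
$$\|e^h\Pi a\|\le2\|e^ha\|\qquad\text{for all }a\in L^2.\tag{3}$$
For $s\in H_k$ we have $\bar\partial(e^{\pm h}s)=\pm e^{\pm h}s\,\bar\partial h$. Applying (H) with $\phi=k\varphi$, so that $\Theta\ge k\omega$, gives
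$$\|(1-\Pi)(e^{\pm h}s)\|\le\tfrac12\|e^{\pm h}s\|.\tag{4}$$

Put $u=e^h\Pi a$, and assume $u\neq0$. The operator $s\mapsto\Pi(e^{-h}s)$ on $H_k$ is self-adjoint and bounded below by $\inf e^{-h}>0$, so it is invertible. Choose $s\in H_k$ such that $u'=e^{-h}s$ satisfies $\Pi u'=\Pi u$.

By (4), this common projection has norm at least $\frac{\sqrt3}2\max(\|u\|,\|u'\|)$. The components of $u$ and $u'$ orthogonal to $H_k$ have norms at most $\frac12\|u\|$ and $\frac12\|u'\|$. Hence $u'\ne0$, and
$$\left(\tfrac34-\tfrac14\right)\|u\|\,\|u'\|\le|\langle u,u'\rangle|=|\langle\Pi a,s\rangle|=|\langle a,s\rangle|\le\|e^ha\|\,\|u'\| .$$
This proves (3).

Now let $y,y'\in U'\cap W$. By (P3) and Hahn–Banach there is $a_y\in L^2$, vanishing outside $B(y,k^{-1/2})$, such that
$$\|a_y\|^2\le Ck^\beta,\qquad s(y)e^{-k\varphi(y)/2}=\langle s,a_y\rangle\quad(s\in H_k).$$
Then $P_k(y',y)=\langle\Pi a_y,a_{y'}\rangle$. Taking $h=\frac12\sqrt k\,d(y,\cdot)$ in (3), we get
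$$|P_k(y',y)|\le2\|e^ha_y\|\,\|e^{-h}a_{y'}\|\le Ck^\beta e^{-\sqrt k\,d(y,y')/2}.$$
Equivalently,
$$|K_k(y,y')|\le Ck^\beta\, e^{k(\varphi(y)+\varphi(y'))/2}\,e^{-\sqrt k\,d(y,y')/2}.$$
Let $y\to\xi$ and then $y'\to\xi'$ in $Z$. The inequality passes to the limit because $\Phi$ is continuous, $K_k$ is separately continuous, and $\varphi$ is upper semicontinuous. ∎

## 4. A polynomial lower bound on the diagonal

**Lemma 4.** *Let $u$ be subharmonic on the unit disc, with $u(0)=0$ and $u\le T$, where $T\ge1$. For $0<r\le e^{-4T}$, the mean of $e^{-u}$ over the circle $|w|=r$ is at most an absolute constant.*

*Proof.* Let $r_0=e^{-2T}$, and let $\lambda$ be the restriction of $\frac1{2\pi}\Delta u$ to the open disc of radius $r_0$. The Riesz decomposition gives
$$T-u(w)=Q(w)+\int\log\left|\frac{1-\bar aw}{w-a}\right|d\lambda(a),$$
where $Q\ge0$ is harmonic on $|w|<r_0$. Setting $w=0$ shows that $Q(0)\le T$, that $\lambda$ has mass at most $\frac12$, and that $\lambda$ has no atom at $0$.

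Since $r\le r_0/(2T+1)$, Harnack's inequality gives $Q(w)\le(1+1/T)Q(0)\le Q(0)+1$ on $|w|=r$. Subtracting the identity at $0$ from the identity at $w$, we get
$$-u(w)\le1+\int\log\frac2{|1-w/a|}\,d\lambda(a)\le1+\int\log\frac2{|\sin\arg(w/a)|}\,d\lambda(a).$$
The last integrand is positive, so we may enlarge $\lambda$ to have mass exactly $\frac12$. By Jensen's inequality and Fubini, the mean of $e^{-u}$ is then at most $e$ times the mean of $(2/|\sin\theta|)^{1/2}$, which is finite. ∎

**Proposition 5.** *For each $x\in U'$ there is an integer $\ell$ such that $P_k(x,x)\ge k^{-\ell}$ for all $k\ge\ell$.*

*Proof.* In this proof constants may depend on $x$. Adding a constant to $\varphi$ does not change $P_k$, so assume $\varphi(x)=0$ and $|\varphi|\le C_0$, with $C_0\ge1$. Shrinking $W$, assume $x\notin W$. Put
$$\rho(z)=|z-x|^2\le1,\qquad \delta=e^{-Rk},$$
where $R$ is a large constant independent of $k$.

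*Step 1: the critical exponent.* Cover $\pi^{-1}(x)$ by finitely many polydiscs as in (P2). Let $c>0$ be the minimum of $b_j/a_j$ over these polydiscs and over all $j$ with $a_j>0$. The monomial formulas show that
$$\rho^{-c}\ \text{ is not $\mu$-integrable on any neighbourhood of }x.\tag{5}$$
They also show that $\rho^{-c/2}$ is integrable. So, if $R$ is large,
$$\int_{\{\rho\le2\delta\}}e^{-k\varphi}d\mu\le Ce^{C_0k}\delta^{c/2}\le C.\tag{6}$$

*Step 2: an estimate on a shell.* We claim that, for $R$ large,
$$\int_{\{\delta\le\rho\le2\delta\}}e^{-k\varphi}\rho^{-c}\,d\mu\le Ck^{\dim Y}.\tag{7}$$
By properness, our polydiscs cover the preimage of the shell. Work in one of them, and let $J=\{j:a_j>0\}$. On the preimage of the shell we have $\prod_{j\in J}|w_j|^{2a_j}\asymp\delta$. So for large $R$ this preimage lies in the union, over $j\in J$, of the sets
$$E_j=\{\,|w_j|\le e^{-4C_0k},\ \ |w_l|^2\ge\delta/C\ \text{ for all }l\in J\,\}.$$
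By the choice of $c$,
$$(\rho\circ\pi)^{-c}\,\nu\le C\prod_{l\in J}|w_l|^{-2}\prod_{l\notin J}|w_l|^{2b_l-2}\,dV .$$
The measure on the right gives $E_j$ mass at most $C(\log1/\delta)^{|J|}\le Ck^{\dim Y}$. Both this measure and $E_j$ are invariant under rotation of $w_j$.

Fix the coordinates other than $w_j$. The function $w_j\mapsto k\varphi(\pi(w))$ is subharmonic and at most $C_0k$. It vanishes at $w_j=0$, because $\pi$ maps $\{w_j=0\}$ to $x$. By Lemma 4, the mean of $e^{-k\varphi\circ\pi}$ over each $w_j$-circle in $E_j$ is at most $C$. This proves (7).

*Step 3: solving $\bar\partial$.* Let $\chi=\chi_0(\rho/\delta)$, where $\chi_0$ is a fixed smooth cutoff equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. Use the weight
$$\phi=k\varphi+c\log\rho+\tfrac1k\log(\rho+\delta).$$
All three terms are psh, and the last lies between $-R$ and $1$. Since $i\partial\rho\wedge\bar\partial\rho\le\rho\,i\partial\bar\partial\rho$, on the shell we have
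$$\Theta\ge\frac1k\,i\partial\bar\partial\log(\rho+\delta)\ge\frac{\delta\;i\partial\rho\wedge\bar\partial\rho}{k\rho(\rho+\delta)^2}\ge\frac{i\partial\rho\wedge\bar\partial\rho}{18k\delta^2}.$$
Thus $|\bar\partial\chi|^2_\Theta\le Ck$. By (H) and (7) there is $v$ with $\bar\partial v=\bar\partial\chi$ and
$$\int_W|v|^2e^{-k\varphi}\rho^{-c}\,d\mu\le Ck^{1+\dim Y}.\tag{8}$$

By (6) and (8), the function $s=\chi-v$ belongs to $H_k$, and $\|s\|^2\le Ck^{1+\dim Y}$. Near $x$, the function $v=1-s$ extends continuously, so (5) and (8) force $s(x)=1$. Therefore
$$P_k(x,x)\ge\frac{|s(x)|^2}{\|s\|^2}\ge C^{-1}k^{-1-\dim Y}.\qquad∎$$

## 5. Proof of Theorem 1

**The homeomorphism.** Suppose $\Phi\xi=\Phi\xi'=x$, and choose $U'$ containing $x$. Propositions 3 and 5 give
$$k^{-\ell}\le P_k(x,x)\le Ck^\beta e^{-\sqrt k\,d(\xi,\xi')/2}$$
for all large $k$. Hence $\xi=\xi'$. So $\Phi$ is a continuous bijection of compact Hausdorff spaces, and is a homeomorphism. We now identify $Z$ with $X$.

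**The dimensions.** Let $j=\dim_{\mathbb C}V$. Since $\Phi$ is Lipschitz, $\dim_{\mathcal H}V\ge2j$. For the upper bound we may assume $j\ge1$.

Stratify $V$ by complex manifolds. This covers $V$ by countably many sets $\Gamma(\frac12\mathbb D^j)$, where $\Gamma$ is a holomorphic map from the unit polydisc $\mathbb D^j$ to one of the sets $U'$. By Proposition 5, each of these is the countable union of the sets
$$S_\ell=\{x\in\Gamma(\tfrac12\mathbb D^j):\ P_k(x,x)\ge k^{-\ell}\text{ for all }k\ge\ell\}.$$
It suffices to show that $\dim_{\mathcal H}S_\ell\le2j$.

By Proposition 3, the holomorphic functions $K_k(\Gamma(\cdot),x')$, for $x'\in U'$, are bounded by $e^{Ck}$ on $\mathbb D^j$. Truncate their Taylor series to degree less than $Dk$ in each variable. By Cauchy's estimates, the error on $\frac12\mathbb D^j$ is at most $Ce^{Ck}2^{-Dk}$. The truncations lie in a vector space of dimension $(Dk)^j$. Since $\varphi$ is bounded, we can therefore fix an integer $D$ so that the following holds for large $k$:

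> For any finite set of points $x_a\in S_\ell$, the matrix $(P_k(x_a,x_b))$ is entrywise within $e^{-k}$ of a matrix $G$ of rank at most $(Dk)^j$.

Put $r_k=k^{-1/2}(\log k)^2$. Suppose $S_\ell$ contains $(Dk)^j+1$ points at mutual distance at least $r_k$. For these points,
$$|G_{aa}|\ge k^{-\ell}-e^{-k},\qquad |G_{ab}|\le Ck^\beta e^{-(\log k)^2/2}+e^{-k}\quad(a\ne b).$$
For large $k$, the matrix $G$ is then strictly diagonally dominant, hence invertible. This contradicts the rank bound.

So for all large $k$, the set $S_\ell$ is covered by $(Dk)^j$ balls of radius $r_k$. For every $\varepsilon>0$ we have $(Dk)^jr_k^{2j+\varepsilon}\to0$, and hence $\dim_{\mathcal H}S_\ell\le2j$.

Finally, $\dim_{\mathbb C}(X\setminus X^\circ)\le n-1$, and $\dim_{\mathbb C}(X\setminus X^{\rm reg})\le n-2$ by normality. This completes the proof of Theorem 1. ∎

## 6. Singular Kähler spaces without an RCD hypothesis

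**Theorem 6.** *Let $(X,\omega_X)$ be a connected compact normal Kähler space of dimension $n$, and let $X^\circ\subset X^{\rm reg}$ be the complement of a proper analytic subset. Let $\psi$ be a bounded $\omega_X$-psh function, smooth on $X^\circ$. Suppose that on $X^\circ$ the form $\omega=\omega_X+i\partial\bar\partial\psi$ satisfies*
$$\omega\ge C^{-1}\omega_X,\qquad\operatorname{Ric}\omega\ge-\Lambda\omega,\qquad\omega^n=e^F\omega_X^n,$$
*with $e^F\in L^p(\omega_X^n)$ for some $p>1$. Then the conclusions of Theorem 1 hold for the completion $Z$ of $(X^\circ,\omega)$.*

This contains [Sz, Theorem 3]. Under conditions (1)–(3) of that paper, the bound $\omega\ge C^{-1}\omega_X$ is the positivity theorem of [CCHSTT], which is also the starting point of the proof in [Sz]. Our other hypotheses then follow directly.

*Proof.* It suffices to show that $Z$ is compact and that each $U$ carries some measure $\mu$ satisfying (P1)–(P3). Write $\Delta=\operatorname{tr}_\omega i\partial\bar\partial$.

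*Step 1: a Sobolev inequality.* Inequalities of this kind are due to Guo–Phong–Song–Sturm [GPSS]. We include a short proof of the one we need.

Let $q=n(p+1)$, and let $G\ge0$ satisfy $\int G^q\omega^n\le1$. By Cauchy–Schwarz, $(1+G)^ne^F$ is bounded in $L^{(p+1)/2}(\omega_X^n)$, independently of $G$. The existence theorem and uniform estimate for such densities [EGZ] give an $\omega$-psh function $\theta$ and a constant $\kappa\in[C^{-1},1]$ with
$$(\omega+i\partial\bar\partial\theta)^n=\kappa^n(1+G)^n\omega^n,\qquad-C\le\theta\le-1 .$$
The arithmetic–geometric mean inequality remains valid for bounded psh functions [Di]. It gives $n+\Delta\theta\ge n\kappa G$ weakly on $X^\circ$.

Let $h$ be Lipschitz with compact support in $X^\circ$. Test this inequality against $h^2/|\theta|$. Integration by parts and completing the square give $\int h^2|\theta|^{-1}\Delta\theta\,\omega^n\le\int|\partial h|^2\omega^n$. So $\int h^2G\,\omega^n\le C\int(h^2+|\partial h|^2)\,\omega^n$. Taking the supremum over $G$ yields
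$$\|h^2\|_{L^{q/(q-1)}(\omega^n)}\le C\int(h^2+|\partial h|^2)\,\omega^n.\tag{9}$$

*Step 2: mean values and compactness.* Choose a quasi-psh function $\tau\le0$, smooth on $X^\circ$, with logarithmic poles along $X\setminus X^\circ$. The functions $\eta_l=\max(1+\tau/l,0)$ have compact support in $X^\circ$ and tend to 1. They satisfy $\Delta\eta_l\ge-C/l$, so
$$\int|\partial\eta_l|^2\omega^n=-\int\eta_l\,\Delta\eta_l\,\omega^n\le C/l.$$
These cutoffs justify the usual Moser iteration from (9) for bounded subsolutions on balls in $X^\circ$. Thus, if $v\ge0$ is smooth and bounded with $\Delta v\ge-nkv$ on $B=B(y,k^{-1/2})$, then for each $\gamma\in(0,1)$,
$$v(y)^\gamma\le C_\gamma k^{C_\gamma}\int_Bv^\gamma\,\omega^n.\tag{10}$$
Taking $v=1$ gives a uniform lower bound for the volumes of balls of any given radius. The total volume is finite, so $Z$ is totally bounded and hence compact.

*Step 3: a measure with analytic singularities.* This step is modelled on Demailly's approximation theorem. The volume form $\mu_0=e^{-\Lambda\varphi}\omega^n$ defines a semipositively curved metric $|\cdot|$ on $K_W^{-1}$. Fix an integer $b\ge2$ with $1+1/b\le p$. Let $(\sigma_l)$ be an orthonormal basis of the holomorphic sections of $K_W^{-b}$ with $\int|\sigma|^2d\mu_0<\infty$, and put $S=\sum|\sigma_l|^2$.

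Since $\mu_0\ge C^{-1}\omega_X^n$, these sections extend to $U^{\rm reg}$. For the same reason, the sum of the squared moduli of their coefficients in a local frame is locally bounded there.

Let $\zeta:U\to\mathbb C^n$ be a coordinate projection with $d\zeta=d\zeta_1\wedge\dots\wedge d\zeta_n\not\equiv0$. We use the Ohsawa–Takegoshi–Manivel theorem [De2, Chapter 13] on the Stein manifold $W\cap\{d\zeta\ne0\}$. For a semipositive line bundle $E$, a point $y$ and a unit vector $e\in E_y$, it gives an $E$-valued holomorphic $n$-form equal to $d\zeta\otimes e$ at $y$. The $L^2$ norm of this form is bounded in terms of $n$ and $\sup|\zeta|$.

Taking $E=K^{-b-1}$ gives $S\mu_0\ge C^{-1}|d\zeta\wedge d\bar\zeta|$. Summing over the coordinate projections, we get $S\ge C^{-1}e^{-F}$. Hence
$$\int_WS^{-1/b}d\mu_0\le C\int e^{(1+1/b)F}\omega_X^n<\infty .$$

Let $\sigma=\sum\lambda_l\sigma_l$, where the $\lambda_l$ are independent standard complex Gaussians. Almost surely this series converges locally uniformly on $U^{\rm reg}$. At each point of $W$, the expectation of $|\sigma|^{-2/b}$ is a fixed finite multiple of $S^{-1/b}$. So we can choose $\sigma$ such that
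$$\mu=|\sigma|^{-2/b}\mu_0$$
has finite mass.

In coordinates on $U^{\rm reg}$, the density of $\mu$ is the $(-2/b)$-th power of the modulus of the holomorphic coefficient of $\sigma$. Thus, up to a constant factor,
$$\mu=|g_1|^{-2/b}\,|d\zeta\wedge d\bar\zeta|,\qquad g_1=\langle\sigma,(d\zeta)^{\otimes b}\rangle,$$
and $g_1$ is holomorphic on $U$ by normality. Remove $\{g_1=0\}$ from $W$. Then (P1) holds, with $\operatorname{Ric}\mu=0$. A resolution on which $\mathfrak m_x$, $g_1$ and $d\zeta$ become monomial gives (P2), with $b_j>0$ because $\mu$ is finite.

*Step 4: (P3).* Fix $U'\Subset U''\Subset U$. By the monomial description, a small positive power of $\omega_X^n/\mu$ is $\omega_X^n$-integrable on $U''$. Since $e^F\in L^p$, Hölder's inequality gives $\int_{U''}(\omega^n/\mu)^\varepsilon\omega^n<\infty$ for some $\varepsilon>0$.

Let $\gamma=\varepsilon/(1+\varepsilon)$ and $v=|s|^2e^{-k\varphi}$, so that $\Delta v\ge-nkv$. For $y\in U'\cap W$ and large $k$ we have $B\subset U''$, and Hölder's inequality gives
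$$\int_Bv^\gamma\omega^n\le\Big(\int_Bv\,d\mu\Big)^\gamma\Big(\int_{U''}(\omega^n/\mu)^\varepsilon\omega^n\Big)^{1-\gamma}.$$
Together with (10), this proves (P3). Sections 3–5 now apply without change. ∎
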